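# TWISTOR BUNDLES, HARMONIC SPINORS AND THE INDEX OF MINIMAL SURFACES IN THE FOUR-SPHERE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Veronese projective plane is the only closed minimal surface in $\mathbf S^4$ of Morse index five, the lowest value possible for a surface that is not a great sphere. No assumption is made on the genus or on orientability. More generally, every closed minimal surface other than these two has index at least $5+m+|e|/2$, where $m$ is its maximal multiplicity and $e$ is its normal Euler number. The Clifford torus attains this bound. The proof lifts the surface to the fibre product $\mathcal{PP}'$ of the two twistor bundles. One factor supplies a harmonic spinor with poles, and the other supplies a twistor spinor whose zero cancels them.

## 1 Introduction

Minimal surfaces of low Morse index in spheres have been studied since the work of Simons [23]. In $\mathbf S^3$, Urbano [24] showed that the lowest index after that of the great sphere is attained only by the Clifford torus. His theorem later became an essential step in the proof of the Willmore conjecture [16].

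This paper deals with the corresponding question in $\mathbf S^4$. There the great sphere has index two, and every other closed minimal surface has index at least five [23, 10]. The Veronese embedding of $\mathbf{RP}^2$ has index exactly five. Is it the only such surface?

The answer is known to be yes among projective planes (see [3] and the references there). Tori have index at least six by a theorem of Kusner and Wang [13]. Bernstein and Ketover [3] recently excluded all orientable surfaces, as part of a theorem on orientable submanifolds of codimension two in even-dimensional spheres. Earlier index estimates for orientable surfaces are due to Ejiri [9], Micallef and Wolfson [18], and Montiel and Urbano [19]. To our knowledge the question has remained open for every non-orientable surface other than $\mathbf{RP}^2$. For embedded non-orientable examples see [12].

We answer the question for all surfaces. The answer follows from the inequality
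$$
\operatorname{Ind}\ \ge\ 5+m+\tfrac12|e| , \tag{1}
$$
which holds for every closed minimal surface except the great sphere and the Veronese surface. It does not involve the genus, and it appears to be new for orientable surfaces too.

Our starting point is Nurowski's idea [20] of working on the fibre product $\mathcal{PP}'$ of the two bundles of totally null planes, with its two independent spin connection forms $E$ and $E'$. A surface, orientable or not, lifts to $\mathcal{PP}'$ by its null tangent lines. We then give the two factors different roles.

Several other ingredients are borrowed. Twistor lifts of surfaces go back to Bryant [4], Friedrich [11], and Eells and Salamon [8]. The $\bar\partial$-form of the second variation is due to Micallef [17, 18]. Tracing the second variation over a family of fields is the method of Lawson and Simons [14]. Multiplying a massless field by a twistor spinor is Penrose's spin raising [22], and harmonic spinors with a pole were used in conformal geometry by Ammann and Humbert [1]. The new steps are the trace identity of Lemma 4.1 and the cancellation of poles in Lemma 4.2.

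Section 2 fixes the notation and collects the known facts that we need.

Section 3 describes the lift to $\mathcal{PP}'$ and the natural structures on it.

Section 4 contains the main construction. For a surface that is not superminimal it produces at least $m+|e|/2$ Jacobi eigenvalues below those of the conformal variations (Theorem 4.1).

Section 5 treats superminimal surfaces (Theorem 5.1).

Section 6 combines the two cases into inequality (1) and the characterization of the Veronese surface (Theorem 6.1, Corollary 6.1). Routine calculations are given in the Appendices.

## 2 Summary of known results

Throughout, $f:\Sigma\to\mathbf S^4\subset\mathbf R^5$ is a smooth minimal immersion of a closed connected surface into the unit sphere. We write $\chi$ for the Euler characteristic of $\Sigma$, $\nu$ for its normal bundle and $A$ for its second fundamental form. For a section $s$ of $\nu\otimes\mathbf C$ put
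$$
\mathcal Js=\Delta^\perp s+\sum_{i,j}\langle A_{ij},s\rangle A_{ij},\qquad
Q(s)=\int_\Sigma\Big(|\nabla^\perp s|^2-\sum_{i,j}|\langle A_{ij},s\rangle|^2\Big).
$$
Here $i,j$ refer to an orthonormal tangent frame, and $\langle\cdot,\cdot\rangle$ is complex bilinear. For smooth $s$ we have $Q(s)=-\int\langle\mathcal Js,\bar s\rangle$.

The second variation of area is $Q(s)-2\int|s|^2$. The Morse index $\operatorname{Ind}f$ is therefore the number of eigenvalues of $-\mathcal J$ smaller than $2$. Let $k$ be the number of negative eigenvalues of $-\mathcal J$, counted with multiplicity, and let $k_0=\dim\ker\mathcal J$. Then
$$
\operatorname{Ind}f\ \ge\ k+k_0. \tag{2}
$$

The *maximal multiplicity* of $f$ is $m=\max_x\#f^{-1}(x)$, so $m=1$ exactly when $f$ is an embedding.

Let $\hat\Sigma\to\Sigma$ be the orientation double cover. It has two components if $\Sigma$ is orientable. The pullback of $\nu$ to $\hat\Sigma$ is oriented, and its Euler number is $2e$, where $e$ is the *normal Euler number* of $f$. Reversing the orientation of $\mathbf S^4$ changes the sign of $e$. The integer $e$ is even, because $w_2(\nu)=w_1(\Sigma)^2+w_2(\Sigma)=0$. For embeddings Whitney's congruence $e\equiv2\chi \pmod 4$ holds [25].

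For $v\in\mathbf R^5$ let $v^\perp$ be the projection of $v$ to $\nu$.

**Lemma 2.1** ([23, 10]). *The fields $v^\perp$ lie in $\ker\mathcal J$. If $f$ is not totally geodesic, then $v^\perp\not\equiv0$ for every $v\ne0$, and hence $k_0\ge5$.*

For the second statement, note that $v^\perp\equiv0$ makes $h=\langle v,f\rangle$ a nonconstant solution of $\nabla^2h=-hg$. By Obata's theorem [21], $\Sigma$ then has curvature one, so $A=0$.

**Lemma 2.2** (Li and Yau [15]). *Suppose that $f$ is not totally geodesic.*

1. *We have $\operatorname{Area}f>4\pi m$.*
2. *If $\Sigma=\mathbf{RP}^2$ and $\operatorname{Area}f=6\pi$, then $f$ is congruent to the Veronese embedding.*

A proof is recalled in Appendix C. We also use the known values of the index in $\mathbf S^4$: two for the great sphere [23], five for the Veronese embedding (see [9, 3]) and six for the Clifford torus [13].

It is worth recalling why orientability matters. If $\Sigma$ is oriented, $\nu$ has a parallel complex structure $J$. Following Micallef [17], one finds $\sum_aQ(Jv_a^\perp)=0$ for an orthonormal basis $v_a$ of $\mathbf R^5$. So either $k\ge1$, or all the fields $Jv^\perp$ lie in $\ker\mathcal J$. Since a five-dimensional real space cannot be $J$-invariant, index five is impossible in both cases. If $\Sigma$ is not orientable, the fields $Jv^\perp$ exist only on $\hat\Sigma$ and are odd under the covering involution. They are not variations of $\Sigma$.

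## 3 Geometry of twistor lifts

### 3.1 Twistor bundles

Let $S$ and $S'$ be the two spinor bundles of $\mathbf S^4$. Each has rank two, a parallel hermitian metric and a parallel antilinear isometry $j$ with $j^2=-1$. We have $T\mathbf S^4\otimes\mathbf C=S\otimes S'$, and complex conjugation is $j\otimes j$. Interchanging $S$ and $S'$ amounts to reversing the orientation.

The totally null planes are $\ell\otimes S'$ and $S\otimes\ell'$, where $\ell\subset S$ and $\ell'\subset S'$ are lines. They form the twistor bundles $\mathcal P$ and $\mathcal P'$. Two planes of opposite type meet in the null line $\ell\otimes\ell'$. This identifies the fibre product $\mathcal{PP}'$ with the bundle of complex null lines [20].

Each complexified tangent plane of $\Sigma$ contains exactly two null lines, and choosing one of them is the same as choosing an orientation. Thus $f$ has a canonical lift $\hat\Sigma\to\mathcal{PP}'$. We make $\hat\Sigma$ a Riemann surface by declaring the chosen line to be $T^{1,0}$. Pullbacks of bundles will not be indicated.

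### 3.2 Natural structures on $\hat\Sigma$

*1) Line bundles.*

The lift defines line bundles $\ell\subset S$ and $\ell'\subset S'$ over $\hat\Sigma$. Their orthogonal complements are $L=j\ell\cong\ell^{-1}$ and $L'=j\ell'\cong\ell'^{-1}$. We have
$$
T^{1,0}=\ell\otimes\ell',\qquad \nu\otimes\mathbf C=N\oplus\bar N,\qquad N=L\otimes\ell'.
$$
The covering involution is antiholomorphic. It interchanges $\ell$ with $L$, $\ell'$ with $L'$, and $N$ with $\bar N$. Adding the values at the two points of a fibre therefore gives complex linear isomorphisms
$$
\Gamma(\hat\Sigma,L)\cong\Gamma(\Sigma,S),\qquad
\Gamma(\hat\Sigma,\ell')\cong\Gamma(\Sigma,S'),\qquad
\Gamma(\hat\Sigma,N)\cong\Gamma(\Sigma,\nu\otimes\mathbf C). \tag{3}
$$
We fix the sign of $e$ by $\deg N=2e$. Since $\deg T^{1,0}=2\chi$, we get
$$
\deg L=e-\chi,\qquad \deg\ell'=e+\chi. \tag{4}
$$
All degrees are taken over the whole of $\hat\Sigma$. Whether or not $\hat\Sigma$ is connected, the Riemann–Roch theorem gives
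$$
h^0(B)\ge\deg B+\chi \tag{5}
$$
for every holomorphic line bundle $B$ over $\hat\Sigma$.

*2) Spin connection 1-forms.*

Let $z=x^1+ix^2$ be a local holomorphic coordinate. Choose unit sections $o$ of $\ell$ and $o'$ of $\ell'$ such that $f_z=\kappa\,o\otimes o'$ with $\kappa>0$. Put $\iota=jo$ and $\iota'=jo'$. The area element is $2\kappa^2dx^1dx^2$, and
$$
n=\iota\otimes o',\qquad \bar n=-o\otimes\iota'
$$
is a unitary frame of $\nu\otimes\mathbf C$. Write
$$
\nabla o=\omega\,o+E\,\iota,\qquad \nabla\iota=-\bar E\,o-\omega\,\iota,
$$
and similarly with primes. The forms $E$ and $E'$ are the pullbacks of the spin connection forms of $\mathcal{PP}'$. The minimal surface equation $\nabla_{\bar z}f_z=0$ implies that both are of type $(1,0)$:
$$
E=\beta\,dz,\qquad E'=\beta'\,dz.
$$

Let $D$ denote the connections induced on $\ell,L,\ell',L'$ and their tensor products, acting on components. For example, $D\alpha=d\alpha-\omega\alpha$ for a section $\alpha\iota$ of $L$, and $D\beta=d\beta-2\omega\beta$. The operator $D_{\bar z}$ makes all these bundles holomorphic. On $N$ and $\bar N$ the connection $D$ is the normal connection. Appendix A shows that
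$$
D_{\bar z}\beta=0,\qquad D_{\bar z}\beta'=0, \tag{6}
$$
$$
[D_z,D_{\bar z}]=\tfrac12\kappa^2-|\beta|^2\ \text{ on }\ell,\qquad
[D_z,D_{\bar z}]=\tfrac12\kappa^2-|\beta'|^2\ \text{ on }\ell'. \tag{7}
$$

In particular $E$ is a holomorphic section of $K\otimes L^2$, where $K$ is the canonical bundle, and similarly for $E'$. Their zero sets are invariant under the covering involution. Hence each of them either vanishes identically or has finitely many zeros. The immersion is called *superminimal* if $E\equiv0$ or $E'\equiv0$. It is totally geodesic if both vanish.

*3) The Jacobi operator.*

For $s=un+w\bar n$ we have, by Appendix B,
$$
\tfrac12\kappa^2\,\mathcal Js=
\big(D_zD_{\bar z}u+|\beta'|^2u-\beta\bar\beta'w\big)\,n+
\big(D_{\bar z}D_zw+|\beta'|^2w-\bar\beta\beta'u\big)\,\bar n. \tag{8}
$$

*4) Harmonic spinors.*

By (3), a meromorphic section of $L$ defines a section $\sigma=\alpha\iota+\gamma o$ of $S$ over $\Sigma$ with finitely many singularities. The term $\gamma o$ comes from the other sheet, whose holomorphic coordinate is $\bar z$. Away from the singularities we therefore have
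$$
D_{\bar z}\alpha=0,\qquad D_z\gamma=0. \tag{9}
$$
This is the Dirac equation along $\Sigma$, and we call its solutions *harmonic spinors*. For them
$$
\nabla_z\sigma=a\,\iota,\quad \nabla_{\bar z}\sigma=c\,o,\qquad\text{where}\quad
a=D_z\alpha+\beta\gamma,\quad c=D_{\bar z}\gamma-\bar\beta\alpha. \tag{10}
$$

*5) Twistor spinors.*

The connection $\nabla_X-\frac12X\cdot$ on $S\oplus S'$ is flat [2]. Its parallel sections $(\psi,\varphi)$, the Killing spinors, form a complex four-dimensional space and take arbitrary values at a given point. Their $S'$-components $\varphi$ are the *twistor spinors*. They satisfy $\nabla_X\varphi=\frac12X\cdot\psi$.

For every $x_0\in\mathbf S^4$ there is a nonzero Killing spinor with $\varphi(x_0)=0$. For a nonzero Killing spinor all zeros of $\varphi$ are isolated. Indeed, at such a zero $\psi\neq0$, and so $\nabla_X\varphi\ne0$ for every real $X\ne0$.

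Clifford multiplication by $o\otimes o'$ maps $S$ into $\ell'$, and multiplication by $\iota\otimes\iota'$ maps $S$ into $L'$. Along the surface we thus have $\nabla_z\varphi\in\ell'$ and $\nabla_{\bar z}\varphi\in L'$. For $\varphi=p\,o'+r\,\iota'$ these conditions read
$$
D_zr=-\beta'p,\qquad D_{\bar z}p=\bar\beta'r. \tag{11}
$$
They are also satisfied by $j\varphi$, whose components are $(-\bar r,\bar p)$.

## 4 Spinors and the Jacobi equation

Let $\sigma$ be a harmonic spinor and $\varphi$ a twistor spinor. Then $\sigma\otimes\varphi$ and $\sigma\otimes j\varphi$ are complex vector fields along $f$. Their normal parts are
$$
s_1=\alpha p\,n-\gamma r\,\bar n,\qquad s_2=-\alpha\bar r\,n-\gamma\bar p\,\bar n. \tag{12}
$$
By construction these fields are defined on $\Sigma$ itself, away from the singularities of $\sigma$.

**Lemma 4.1.** *Away from the singularities of $\sigma$,*
$$
\tfrac12\kappa^2\mathcal Js_1=\bar\beta'a\,r\,n+\beta'c\,p\,\bar n,\qquad
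\tfrac12\kappa^2\mathcal Js_2=\bar\beta'a\,\bar p\,n-\beta'c\,\bar r\,\bar n. \tag{13}
$$
*Consequently:*

1. *The identity $\langle\mathcal Js_1,\bar s_1\rangle+\langle\mathcal Js_2,\bar s_2\rangle=0$ holds pointwise.*
2. *If $\mathcal Js_1=\mathcal Js_2=0$ on an open set where $\beta'\neq0$ and $\varphi\ne0$, then $\sigma=0$ on that set.*

*Proof.* Put $u=\alpha p$ and $w=-\gamma r$. By (9) and (11),
$$
D_{\bar z}u=\bar\beta'\alpha r,\qquad D_zw=\beta'\gamma p.
$$
By (6) we have $D_z\bar\beta'=0$ and $D_{\bar z}\beta'=0$. Using (11) again we obtain
$$
D_zD_{\bar z}u=\bar\beta'r\,D_z\alpha-|\beta'|^2u,\qquad
D_{\bar z}D_zw=\beta'p\,D_{\bar z}\gamma-|\beta'|^2w.
$$
Substitution in (8) gives the first formula in (13). The second follows on replacing $(p,r)$ by $(-\bar r,\bar p)$.

From (12) and (13),
$$
\tfrac12\kappa^2\langle\mathcal Js_1,\bar s_1\rangle=\bar\beta'a\bar\alpha\,r\bar p-\beta'c\bar\gamma\,p\bar r.
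$$
The same replacement changes the signs of both $r\bar p$ and $p\bar r$. This proves 1.

Under the assumptions of 2, formulae (13) give $a=c=0$. By (10), $\sigma$ is then parallel on the open set. But the curvature $[\nabla_z,\nabla_{\bar z}]$ of $S$ has the nonzero eigenvalues $\pm\frac12\kappa^2$ (Appendix A). Hence $\sigma=0$ there. $\Box$

When $e=0$, inequality (5) does not guarantee any nonzero smooth harmonic spinor. The next lemma allows us to use singular ones.

Fix $x_0\in f(\Sigma)$ and a nonzero twistor spinor $\varphi$ with $\varphi(x_0)=0$. Let $Y$ be the divisor on $\hat\Sigma$ consisting of all points that map to $x_0$, each taken once.

**Lemma 4.2.** *If $\sigma$ comes from an element of $H^0(\hat\Sigma,L(Y))$, then $s_1$ and $s_2$ extend to Lipschitz sections over $\Sigma$, and*
$$
Q(s_1)+Q(s_2)=0. \tag{14}
$$

*Proof.* Centre the coordinate $z$ at a point of $Y$. The functions $z\alpha$ and $\bar z\gamma$ are smooth, since the poles on both sheets are at most simple.

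At $z=0$ we have $p=r=0$, and then (11) gives $\partial_{\bar z}p=\partial_zr=0$ there. Hence
$$
p=p_1z+p_2,\qquad r=r_1\bar z+r_2,
$$
where $p_1,r_1$ are constants and $p_2,r_2$ are smooth functions of order $O(|z|^2)$. The quotient of a smooth $O(|z|^2)$ function by $z$ or $\bar z$ tends to zero and has bounded gradient. So $p/z$ and $r/\bar z$ are Lipschitz, and so are their conjugates $\bar p/\bar z$ and $\bar r/z$. All four coefficients in (12) are therefore Lipschitz.

Now remove discs of radius $\varepsilon$ around the points of $f^{-1}(x_0)$ and integrate by parts. Since $s_b$ and $\nabla^\perp s_b$ are bounded for $b=1,2$, the boundary terms are $O(\varepsilon)$. The interior terms add up to zero by Lemma 4.1. Letting $\varepsilon\to0$ gives (14). $\Box$

**Theorem 4.1.** *If $f$ is not superminimal, then $k\ge m+\frac12|e|$.*

*Proof.* Neither $E$ nor $E'$ vanishes identically, so we are free to label the spinor bundles in such a way that $e\ge0$. Choose $x_0$ with $m$ preimages. Then $\deg Y=2m$, and (4) and (5) give
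$$
h^0(L(Y))\ \ge\ (e-\chi)+2m+\chi=e+2m. \tag{15}
$$

Let $\rho_1,\dots,\rho_k$ be a real basis of the sum of the negative eigenspaces of $-\mathcal J$. Consider the complex linear map
$$
H^0(\hat\Sigma,L(Y))\longrightarrow\mathbf C^{2k},\qquad
\sigma\longmapsto\Big(\int_\Sigma\langle s_b,\rho_i\rangle\Big)_{b=1,2;\ i=1,\dots,k}.
$$
In view of (15) it suffices to show that this map is injective.

Let $\sigma$ be in its kernel. By Lemma 4.2, $s_1$ and $s_2$ belong to $W^{1,2}$. They are orthogonal to all negative eigenspaces, so $Q(s_1)\ge0$ and $Q(s_2)\geq0$. By (14) both numbers vanish. Expansion in eigensections now shows that $s_1,s_2\in\ker\mathcal J$.

Outside a finite subset of $\Sigma$ the spinor $\sigma$ is smooth, $\beta'\ne0$ and $\varphi\neq0$. The second part of Lemma 4.1 gives $\sigma=0$. $\Box$

## 5 Superminimal surfaces

In this section $f$ is superminimal, and the spinor bundles are labelled so that $\beta'\equiv0$. Put $d=\operatorname{Area}f/2\pi$. The degree of a line bundle is $\frac1\pi\int[D_z,D_{\bar z}]\,dx^1dx^2$, and $\hat\Sigma$ has area $4\pi d$. Hence (4) and (7) give
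$$
d=\deg\ell'=e+\chi. \tag{16}
$$
Thus $d$ is an integer with the same parity as $\chi$. For orientable surfaces, formula (16) and the next lemma are known [11, 9, 18, 19].

**Lemma 5.1.** *We have $k=0$ and $k_0\ge d+e$.*

*Proof.* Use (3) to identify normal fields on $\Sigma$ with sections $un$ of $N$ over $\hat\Sigma$. By (8), $-\mathcal J$ becomes the operator $-2\kappa^{-2}D_zD_{\bar z}$. Integration by parts shows that it is nonnegative and that its kernel is $H^0(\hat\Sigma,N)$. By (5) and (16), $h^0(N)\ge2e+\chi=d+e$. $\Box$

**Lemma 5.2.** *If $f$ is neither totally geodesic nor congruent to the Veronese embedding, then $d\ge4$ and $(d,\chi)\ne(4,2)$.*

*Proof.* Lemma 2.2 gives $d>2m\ge2$. Suppose that $d=3$. Then $\chi$ is odd, so $\hat\Sigma$ is connected.

By (11), the component $p\,o'$ of every twistor spinor is a holomorphic section of $\ell'$. If it vanishes on all of $\hat\Sigma$, then $\varphi$ vanishes along $f$ by (3). This forces the Killing spinor to be zero, since otherwise the zeros of $\varphi$ are isolated. Hence $h^0(\ell')\ge4$.

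On a connected curve of positive genus, a line bundle of degree three has at most three independent sections. So $\hat\Sigma$ is a sphere, and $\Sigma$ is a projective plane of area $6\pi$. By Lemma 2.2 it is the Veronese surface, which was excluded.

Finally, $E$ is a holomorphic section of $K\otimes L^2$ with finitely many zeros. By (4) and (16),
$$
0\le\deg(K\otimes L^2)=-2\chi+2(e-\chi)=2d-6\chi.
$$
This rules out $(d,\chi)=(4,2)$. $\Box$

**Theorem 5.1.** *If $f$ is superminimal, and is neither totally geodesic nor congruent to the Veronese embedding, then $k_0\ge5+m+\frac12|e|$.*

*Proof.* We have $e=d-\chi>0$. By Lemma 5.1,
$$
k_0-m-\tfrac12e\ \ge\ \tfrac12(3d-\chi)-m. \tag{17}
$$
Recall that $2m<d$.

If $d$ is odd, then $m\le\frac12(d-1)$, $d\ge5$ and $\chi\le1$. The right side of (17) is at least $d+\frac12(1-\chi)\ge5$.

If $d$ is even, then $m\le\frac12d-1$, and the right side is at least $d+1-\frac12\chi$. This is at least $6$ when $d\ge6$. When $d=4$, Lemma 5.2 and the parity of $\chi$ give $\chi\le0$, so it is at least $5$. $\Box$

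## 6 Surfaces of low index

**Theorem 6.1.** *Let $f:\Sigma\to\mathbf S^4$ be a minimal immersion of a closed connected surface, orientable or not, with maximal multiplicity $m$ and normal Euler number $e$. If $f$ is neither totally geodesic nor congruent to the Veronese embedding of $\mathbf{RP}^2$, then*
$$
\operatorname{Ind}f\ \ge\ 5+m+\tfrac12|e|.
$$

*Proof.* If $f$ is superminimal, combine (2) with Theorem 5.1. Otherwise $k_0\ge5$ by Lemma 2.1 and $k\geq m+\frac12|e|$ by Theorem 4.1, and (2) applies again. $\Box$

The Clifford torus has $m=1$, $e=0$ and index six, so it gives equality. Since $m\ge1$ always, we obtain the answer to the question of Section 1.

**Corollary 6.1.** *A closed connected immersed minimal surface in $\mathbf S^4$ has index at most five if and only if it is a great sphere, of index two, or the Veronese projective plane, of index five.*

Theorem 6.1 and Whitney's congruence also restrict the next value of the index.

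**Corollary 6.2.** *A closed connected immersed minimal surface of index six in $\mathbf S^4$ is embedded, has $e=0$ and has even Euler characteristic. In particular, every such surface of odd Euler characteristic other than the Veronese surface has index at least seven.*

Theorem 4.1 and Lemma 5.1 give a spectral characterization of superminimality. For the orientable case compare [18, 19].

**Corollary 6.3.** *The lowest eigenvalue of the stability operator $-\mathcal J-2$ equals $-2$ if $f$ is superminimal, and is smaller than $-2$ otherwise.*

We have not classified the surfaces of index six. Among tori only the Clifford torus has this index [13]. The genus cancels in (15), so our argument does not bound it.

## Appendix A

Here we derive (6) and (7). The curvature of the unit sphere is $R(X,Z)W=\langle Z,W\rangle X-\langle X,W\rangle Z$, and $\langle f_z,f_{\bar z}\rangle=\kappa^2$. Hence $R(f_z,f_{\bar z})$ multiplies $o\otimes o'$ by $\kappa^2$, multiplies $\iota\otimes\iota'$ by $-\kappa^2$, and annihilates $n$ and $\bar n$.

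The curvatures of $S$ and $S'$ are trace-free. It follows that $[\nabla_z,\nabla_{\bar z}]$ multiplies $o$ and $o'$ by $\frac12\kappa^2$, and multiplies $\iota$ and $\iota'$ by $-\frac12\kappa^2$.

On the other hand, for any function $\gamma$,
$$
\nabla_{\bar z}(\gamma o)=(D_{\bar z}\gamma)\,o,\qquad
\nabla_z(\gamma o)=(D_z\gamma)\,o+\beta\gamma\,\iota.
$$
Differentiating once more gives
$$
[\nabla_z,\nabla_{\bar z}](\gamma o)=\big([D_z,D_{\bar z}]\gamma+|\beta|^2\gamma\big)\,o-(D_{\bar z}\beta)\,\gamma\,\iota.
$$
Comparison with $\frac12\kappa^2\gamma o$ yields the unprimed equations in (6) and (7). The primed ones follow in the same way.

## Appendix B

Here we derive (8). The normal part of $\nabla_zf_z$ is
$$
A_{zz}=\kappa(\beta\,n-\beta'\,\bar n),
$$
and $A_{z\bar z}=0$. Since $g^{z\bar z}=\kappa^{-2}$, we have
$$
\sum_{i,j}\langle A_{ij},s\rangle A_{ij}=\kappa^{-4}\big(\langle A_{zz},s\rangle A_{\bar z\bar z}+\langle A_{\bar z\bar z},s\rangle A_{zz}\big).
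$$
For $s=un+w\bar n$, using $\langle n,n\rangle=0$ and $\langle n,\bar n\rangle=1$, this becomes
$$
\kappa^2\sum_{i,j}\langle A_{ij},s\rangle A_{ij}=(|\beta|^2+|\beta'|^2)\,s-2\beta\bar\beta'w\,n-2\bar\beta\beta'u\,\bar n.
$$

Next, $\kappa^2\Delta^\perp=D_zD_{\bar z}+D_{\bar z}D_z$. By (7), the commutator $[D_z,D_{\bar z}]$ equals $|\beta|^2-|\beta'|^2$ on $N$ and its negative on $\bar N$. Therefore
$$
\kappa^2\Delta^\perp s=2(D_zD_{\bar z}u)\,n+2(D_{\bar z}D_zw)\,\bar n-(|\beta|^2-|\beta'|^2)\,s.
$$
Adding the last two formulae and dividing by two gives (8).

## Appendix C

Here we recall the proof of Lemma 2.2. For $|v|\le1$ put $h=\langle v,f\rangle$. From $\Delta h=-2h$ and $|\nabla h|^2=|v|^2-h^2-|v^\perp|^2$ we get
$$
\Delta\log(1-h)=-1+\frac{1-|v|^2+|v^\perp|^2}{(1-h)^2}\qquad\text{where }h<1. \tag{18}
$$

First let $v\in\mathbf S^4$ have $m$ preimages. Near each of them $1-h$ is asymptotic to half the squared distance. Integrating (18) gives
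$$
\operatorname{Area}f=4\pi m+\int_\Sigma\frac{|v^\perp|^2}{(1-h)^2}.
$$
The integral is positive by Lemma 2.1. This proves the first statement.

A conformal transformation $\phi$ of $\mathbf S^4$ multiplies the metric by $(1-|v|^2)/(1-\langle v,x\rangle)^2$ for some $v$ with $|v|<1$. Integrating (18) for this $v$ shows that $\operatorname{Area}(\phi\circ f)\le\operatorname{Area}f$. By Lemma 2.1, equality holds only if $v=0$, that is, only if $\phi$ is an isometry.

Now let $\Sigma=\mathbf{RP}^2$ have area $6\pi$. Let $g_0$ be the metric of constant curvature $1/3$ in its conformal class. It has area $6\pi$ and first nonzero eigenvalue $2$. By Hersch's balancing lemma (see [15]) we can choose $\phi$ so that $\phi\circ f$ has mean zero with respect to $g_0$. Then
$$
12\pi=2\int|\phi\circ f|^2dA_{g_0}\le\int|d(\phi\circ f)|^2_{g_0}dA_{g_0}=2\operatorname{Area}(\phi\circ f)\le12\pi.
$$
Equality holds throughout. So $\phi$ is an isometry and $\Delta_{g_0}f=-2f$. Since $|f|=1$, it follows that $|df|^2_{g_0}=2$, and so the conformal map $f$ is isometric for $g_0$. A minimal projective plane of constant curvature $1/3$ in $\mathbf S^4$ is congruent to the Veronese surface [5, 6, 7].
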